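# Global small solutions of cubic quasilinear wave equations in planar periodic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study quasilinear wave equations with a cubic nonlinearity in two space dimensions. In a homogeneous medium this power is critical: unless the nonlinearity has a special structure, arbitrarily small smooth waves can break down in finite time. We show that the dispersion of a periodic medium removes this breakdown. The coefficients are smooth, doubly periodic and separable, with an impedance that is non-constant in both directions. The contrast is arbitrary. For every cubic nonlinearity, small compactly supported data then generate global smooth solutions, and these solutions scatter. No null, sign or non-resonance condition is needed. The proof rests on a curvature estimate for all Bloch dispersion surfaces and on the resulting decay $t^{-1/2+\sigma}$ in $L^4$, which is optimal up to $\sigma>0$.

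**Keywords:** quasilinear wave equation, periodic media, shock formation, dispersion, Bloch analysis

**MSC:** 35L72, 35B27, 35B40

## 1 Introduction

A periodic medium disperses waves, and a nonlinearity steepens them. We prove for a class of planar media that, at small amplitude, the first effect dominates for all times.

We consider solutions $u:\mathbb R^2\times[0,\infty)\to\mathbb R$ of

$$
\partial_t^2u+Hu=\sum_{\alpha,\beta=0}^2 g^{\alpha\beta}(x,\partial u)\,\partial_\alpha\partial_\beta u+f(x,\partial u),\qquad H=-\rho^{-1}\nabla\cdot(a\nabla), \tag{1.1}
$$

with initial conditions

$$
u(\cdot,0)=u_0,\qquad \partial_tu(\cdot,0)=u_1. \tag{1.2}
$$

Here $\partial_0=\partial_t$ and $\partial u=(\partial_tu,\nabla u)$. The density $\rho$ and the matrix $a$ are periodic, and the right hand side vanishes to third order. A model case is

$$
\partial_t^2u=\partial_1\big(a_1(x_1)\partial_1u\big)+\partial_2\big(a_2(x_2)\partial_2u\big)+(\partial_tu)^2\partial_t^2u. \tag{1.3}
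$$

For constant $a_1,a_2$, small solutions of (1.3) form shocks. We show that they do not if $a_1$ and $a_2$ are periodic and non-constant, however weak the oscillation is.

### Known results on dispersion and on shock formation

The dispersion of long waves in periodic media was described by Santosa and Symes [SS]. Dohnal, Lamacz and Schweizer [DLS] justified a well-posed dispersive model for linear waves in general media of period $\varepsilon$, on times of order $\varepsilon^{-2}$. For planar media with reflection symmetries they also derived a linearized KdV equation along rays, with a dispersion coefficient $\kappa(\varphi)\le0$. Models of higher order reach longer times [BG, ALR].

LeVeque and Yong [LY] observed numerically that this dispersion can replace shocks by solitary waves. Suppression of shocks by a variable impedance was investigated further by Ketcheson and LeVeque [KL] and, in the plane, by Quezada de Luna and Ketcheson [QK]. Rigorous approximation results for nonlinear waves, such as [DR], concern long but finite time intervals.

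In a homogeneous planar medium, cubic nonlinearities are critical, just as quadratic ones are in three dimensions [J]. Solutions of amplitude $\delta$ exist up to times $\exp(c\delta^{-2})$, and globally under the cubic null condition [G, Ho, A1]. When this condition fails, Alinhac [A2] proved finite time blow-up of second derivatives for equations such as (1.3) with constant coefficients, under a non-degeneracy condition on the data. Global existence beyond the null condition is known under sign conditions on the nonlinearity; see Yu [Y] and the references there.

#### Bloch analysis

The vector field method behind the homogeneous theory is not available in a periodic medium. One must work with the Bloch dispersion surfaces. A quasilinear equation involves all of them, including those next to arbitrarily narrow spectral gaps.

In one dimension, decay estimates are due to Firsova [F], Korotyaev [K] and Cuccagna [C1, C2]. They yield small data scattering for Schrödinger equations with powers $p\ge7$ [CV]. In higher dimensions there are large-scale estimates for low frequencies [DG], and estimates for lattice equations, which have a single band [BoG]. We are not aware of an earlier global existence theorem for (1.1) in a multi-dimensional periodic medium without structural conditions on the nonlinearity.

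### New results

**Global existence.** Theorem 2.2 gives global existence and scattering for every cubic nonlinearity in every smooth separable medium with non-constant impedances. By scaling, it applies to (1.3) with coefficients $a_j(x_j/\varepsilon)$ for each fixed $\varepsilon>0$. Replacing these coefficients by their homogenized values therefore changes the small data theory from global existence to blow-up.

**A curvature lemma.** In our setting the dispersion surfaces are the graphs of $\omega(k)=(\lambda_1(k_1)+\lambda_2(k_2))^{1/2}$, where the $\lambda_j$ are one-dimensional band functions. As $k\to0$ along rays, $\det\nabla^2\omega$ tends to $3\det(A)\,\kappa(\varphi)$, with the homogenized matrix $A$ and the coefficient $\kappa$ of [DLS]. Lemma 3.4 controls this determinant on all bands: it is smaller than $\eta$ only on a set of measure $O(\eta|\log\eta|)$, with constants that grow polynomially in the frequency. The proof exploits the Herglotz property of the quasimomentum [MO], whose relevance for group velocities goes back to Korotyaev [K].

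**Decay estimates.** From the curvature lemma we obtain the decay $t^{-1/2+\sigma}$ in $L^4$, compared with $t^{-1/4}$ in a homogeneous medium. This makes cubic terms subcritical. No classification of caustics is required. Related $L^4$ bounds for a fixed surface were proved by Erdős and Salmhofer [ES], and our level set argument is in the spirit of the treatment of Tarry's problem in [ACK]. A second estimate, based on one-dimensional smoothing as in [KPV], provides the exact rate $t^{-1/2}$ in $L^\infty$. The nonlinear argument combines these estimates with energy bounds, following the scheme of Klainerman and Ponce [KP].

Separability is essential for our proof, and the admissible amplitude depends on the medium. We do not treat non-separable media or quadratic nonlinearities. In particular, the simulations of [QK] are not covered.

## 2 A global existence result

We write $\langle t\rangle=(1+t^2)^{1/2}$ and $\|\cdot\|_p$ for the norm of $L^p$. The letters $c,C$ denote positive constants, and $X\asymp Y$ means $cY\le X\le CY$. Exponents in expressions such as $N^C$ are absolute constants.

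### 2.1 Main result

**Assumption 2.1.** The functions $\rho_1,\rho_2,a_1,a_2:\mathbb R\to(0,\infty)$ are smooth and $1$-periodic, and

$$
\rho(x)=\rho_1(x_1)\rho_2(x_2),\qquad a(x)=\operatorname{diag}\big(a_1(x_1)\rho_2(x_2),\ \rho_1(x_1)a_2(x_2)\big).
$$

Neither of the impedances $\sqrt{\rho_1a_1}$, $\sqrt{\rho_2a_2}$ is constant. The functions $g^{\alpha\beta}=g^{\beta\alpha}$ and $f$ are smooth on $\mathbb R^2\times\{|p|\le1\}$, all their derivatives are bounded, and

$$
|g^{\alpha\beta}(x,p)|\le C|p|^2,\qquad |f(x,p)|\le C|p|^3.
$$

The choice $\rho_j=1$ gives the medium of (1.3). The choice $\rho_j=a_j$ gives isotropic media with constant sound speed.

**Theorem 2.2 (Global existence and scattering).** *Let Assumption 2.1 hold and let $\sigma>0$. There is an integer $M$, and for every $R\ge1$ there are $\delta_0,C>0$, with the following property. Let $u_0,u_1\in C_c^\infty(B_R)$ satisfy $\delta:=\|u_0\|_{H^{M+1}}+\|u_1\|_{H^M}\le\delta_0$.*

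1. ***Existence.*** *Problem (1.1)–(1.2) has a unique smooth solution for all $t\ge0$.*

2. ***Decay.*** *The solution satisfies*
$$
\|\partial u(t)\|_{W^{1,\infty}}\le C\delta\langle t\rangle^{-1/2},\qquad \|\partial u(t)\|_{4}\le C\delta\langle t\rangle^{-1/2+\sigma},\qquad \|\partial u(t)\|_{H^M}\le C\delta\langle t\rangle^{C\delta^2}. \tag{2.1}
$$

3. ***Scattering.*** *There is a finite energy solution $v$ of $\partial_t^2v+Hv=0$ with $\|\partial(u-v)(t)\|_2\le C\delta^3\langle t\rangle^{-1/6}$.*

The exponent $1/2$ in the $L^4$ bound cannot be improved. Indeed, the energy does not decay and is contained in a set of area $O(t^2)$.

### 2.2 Proof of Theorem 2.2

The operator $H$ is self-adjoint and non-negative in $L^2(\rho\,dx)$. We set $\Lambda=H^{1/2}$ and let $\mathcal D$ denote any of the operators

$$
\mathcal D=\partial_1^{r_1}\partial_2^{r_2}\Lambda^\iota,\qquad \iota\in\{-1,0,1\},\quad r_1+r_2\le2,\quad r_1+r_2+\iota\ge0 .
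$$

The proof uses two linear estimates, which are shown in Sections 4 and 5.

**Theorem 2.3 (Dispersive estimate).** *For every $\sigma>0$ there are $m$ and $C$ such that, for $\phi\in C_c^\infty(\mathbb R^2)$ and $t\in\mathbb R$,*

$$
\|\mathcal De^{it\Lambda}\phi\|_4\le C\langle t\rangle^{-1/2+\sigma}\|\phi\|_{W^{m,1}}, \tag{2.2}
$$

$$
\|\mathcal De^{it\Lambda}\phi\|_{10/3}\le C\langle t\rangle^{-2/5+\sigma}\|\phi\|_{W^{m,10/9}}. \tag{2.3}
$$

**Theorem 2.4 (Uniform estimate).** *There are $m$ and $C$ such that, for all $R\ge1$, $\phi\in C_c^\infty(B_R)$ and $t\in\mathbb R$,*

$$
\|\mathcal De^{it\Lambda}\phi\|_\infty\le C\big(\langle t\rangle^{-1/2}R^{1/6}+\langle t\rangle^{-9/16}R^{1/5}\big)\|\phi\|_{W^{m,10/9}}. \tag{2.4}
$$

Hölder's inequality gives $\|\phi\|_1\le CR^{1/5}\|\phi\|_{10/9}$. The point of (2.4) is that the leading term has a smaller power of $R$ and no loss in $t$.

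*Proof of Theorem 2.2.* We may assume $\sigma\le1/200$ and prove (2.1) with $7\sigma$ in place of $\sigma$. We fix $m\ge1$ as in Theorems 2.3 and 2.4, and an even integer $M$ with $\vartheta:=(m+1)/(M-2)\le\sigma$. After division by $1-g^{00}$ we may assume $g^{00}=0$; this preserves the hypotheses for small $|p|$. Let $F$ denote the right hand side of (1.1).

By the local theory [T, Chapter 16], a unique smooth solution exists as long as $\|\partial u\|_{W^{1,\infty}}$ remains small, and its support at time $t$ lies in $B_{R+Ct}$. Suppose that, on some interval $[0,T_*)$,

$$
\|\partial u(t)\|_{W^{1,\infty}}\le K\delta\langle t\rangle^{-1/2},\qquad \|\partial u(t)\|_{10/3}\le K\delta\langle t\rangle^{-2/5+\sigma}. \tag{2.5}
$$

We show that $K$ can be replaced by $K/2$ if $K$ is large and $\delta$ is small. Constants $C$ do not depend on $K$.

*Step 1: Energy estimate.* We apply $H^{M/2}$, which commutes with the left hand side of (1.1). The function $w=H^{M/2}u$ satisfies

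$$
\partial_t^2w+Hw-\sum g^{\alpha\beta}\partial_\alpha\partial_\beta w=\sum[H^{M/2},g^{\alpha\beta}]\partial_\alpha\partial_\beta u+\sum g^{\alpha\beta}[H^{M/2},\partial_\alpha\partial_\beta]u+H^{M/2}f .
$$

The expression $[H^{M/2},\partial_\alpha\partial_\beta]u$ contains only spatial derivatives of $\partial u$ of order at most $M$. By Moser's estimates [T, Chapter 13], the right hand side is bounded in $L^2$ by $C\|\partial u\|_{W^{1,\infty}}^2\|\partial u\|_{H^M}$. The first derivatives of $g^{\alpha\beta}(x,\partial u)$ in $x$ and $t$ are bounded by $C\|\partial u\|^2_{W^{1,\infty}}$.

Let $\mathcal E$ be the sum, over $w=u$ and $w=H^{M/2}u$, of

$$
\int\Big(\rho|\partial_tw|^2+a\nabla w\cdot\nabla w+\rho\sum_{i,l=1}^2g^{il}\partial_iw\,\partial_lw\Big)dx .
$$

Elliptic regularity gives $\mathcal E\asymp\|\partial u\|_{H^M}^2$. Multiplication of the equations by $\rho\,\partial_tw$ gives $\mathcal E'\le C\|\partial u\|_{W^{1,\infty}}^2\mathcal E$. Hence

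$$
\|\partial u(t)\|_{H^M}\le C\delta\langle t\rangle^{CK^2\delta^2}\le C\delta\langle t\rangle^{1/4}. \tag{2.6}
$$

*Step 2: The source term.* We interpolate (2.5) with (2.6), using $H^M\subset W^{M-2,\infty}\cap W^{M-2,10/3}$ and $\vartheta\le\sigma$. This yields

$$
\|\partial u\|_{W^{m+1,\infty}}\le CK\delta,\qquad \|\partial u\|_{W^{m+1,10/3}}\le CK\delta\langle t\rangle^{-2/5+2\sigma}.
$$

Each spatial derivative of $F$ of order at most $m$ is bounded by a sum of products of at least three derivatives of $\partial u$, each of order at most $m+1$. Placing three factors in $L^{10/3}$, we find

$$
\|F(t)\|_{W^{m,10/9}}\le CK^3\delta^3\langle t\rangle^{-6/5+6\sigma}. \tag{2.7}
$$

*Step 3: Conclusion.* We use Duhamel's formula

$$
u(t)=\cos(t\Lambda)u_0+\frac{\sin(t\Lambda)}{\Lambda}u_1+\int_0^t\frac{\sin((t-\tau)\Lambda)}{\Lambda}F(\tau)\,d\tau .
$$

The resulting formulas for $\partial u$ and $\nabla\partial u$ contain only operators $\mathcal De^{\pm it\Lambda}$. Since (2.7) is integrable in time, (2.3) gives

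$$
\|\partial u(t)\|_{10/3}\le C(\delta+K^3\delta^3)\langle t\rangle^{-2/5+\sigma}.
$$

The source $F(\tau)$ is supported in a ball of radius $C\langle\tau\rangle$. By (2.4), the integral term contributes to $\|\partial u(t)\|_{W^{1,\infty}}$ at most

$$
CK^3\delta^3\int_0^t\Big(\langle t-\tau\rangle^{-1/2}\langle\tau\rangle^{-31/30+6\sigma}+\langle t-\tau\rangle^{-9/16}\langle\tau\rangle^{-1+6\sigma}\Big)d\tau\le CK^3\delta^3\langle t\rangle^{-1/2}.
$$

The initial data contribute $C\delta\langle t\rangle^{-1/2}$. This improves (2.5), so the solution is global, and the first and third bounds in (2.1) hold.

By (2.7) and the size of the support, $\|F(\tau)\|_{W^{m,1}}\le C\delta^3\langle\tau\rangle^{-1+6\sigma}$. Thus (2.2) gives $\|\partial u(t)\|_4\le C\delta\langle t\rangle^{-1/2+7\sigma}$. Finally, $W^{1,10/9}\subset L^2$ implies $\int_t^\infty\|F\|_2\,d\tau\le C\delta^3\langle t\rangle^{-1/6}$, which is the scattering statement. ∎

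## 3 Curvature of the dispersion surfaces

By Assumption 2.1, $H=L_1+L_2$ with $L_j=-\rho_j^{-1}\partial_j(a_j\partial_j)$. In Sections 3.1 and 3.2 we consider one of these operators and omit the index.

### 3.1 Band functions

We recall some facts of Floquet theory [E]. Let $\Delta(E)$ be half the trace of the monodromy matrix of $L\psi=E\psi$. The spectrum of $L$ is $\{E\ge0:|\Delta(E)|\le1\}$. The *band edges* are the solutions of $\Delta=\pm1$, including closed gaps. There is an even, real analytic function $\lambda$ on $\mathbb R\setminus\pi\mathbb Z$ with

$$
\Delta(\lambda(k))=\cos k,\qquad \lambda'(k)>0\ \text{ for }k>0, \tag{3.1}
$$

which maps $(n\pi,(n+1)\pi)$ onto the interior of the $n$-th band. The min-max principle gives $\lambda(k)\asymp k^2$, and the Feynman–Hellmann formula gives $|\lambda'(k)|\le C|k|$.

The Liouville transformation $dy=\sqrt{\rho/a}\,dx$ turns $L$ into Hill's operator with potential $V=\zeta''/\zeta$, where $\zeta=(\rho a)^{1/4}$ and the derivatives are taken in $y$. We use two consequences.

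First, $|\Delta(E)|\le Ce^{C|\operatorname{Im}\sqrt E|}$. By Cauchy's estimates, $|\Delta'|+|\Delta''|\le C$ on $[0,\infty)$.

Second, *at least one spectral gap is open*. Otherwise Borg's theorem [B] shows that $V$ is constant. Integrating $\zeta''=V\zeta$ over a period gives $V=0$, so that $\zeta$ is constant, contrary to Assumption 2.1.

Let $\psi(\cdot,k)$ be the Bloch wave for $\lambda(k)$, with $\psi(x+1,k)=e^{ik}\psi(x,k)$ and $\int_0^1|\psi|^2\rho=1$. For $x,x'\in[0,1)$, $n\in\mathbb Z$ and $r\le2$, the kernel of $\partial_x^r\theta(L)$ with respect to $\rho\,dx'$ at the point $(x+n,x')$ is

$$
\frac1{2\pi}\int_{\mathbb R}e^{ink}\theta(\lambda(k))B(k)\,dk,\qquad B(k):=\partial_x^r\psi(x,k)\,\overline{\psi(x',k)}. \tag{3.2}
$$

All estimates for $B$ are uniform in $x$ and $x'$.

**Lemma 3.1 (Regularity).** *Let $D(k):=|\Delta'(\lambda(k))|$.*

*(a) There holds $D(k)\ge c\langle k\rangle^{-1}\operatorname{dist}(k,\pi\mathbb Z)$. There is $c_0>0$ such that $|\lambda'|\le c_0$ implies $|\lambda''|\ge c_0$ and $1/D\le2|\lambda''|$.*

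*(b) The functions $\lambda$ and $B$ extend holomorphically to the disc of radius $cD(k)\langle k\rangle^{-2}$ about $k$, and they are bounded there by $C\langle k\rangle^C$.*

*(c) The functions $\lambda$ and $B$ are analytic at $k=0$, with $\lambda''(0)>0$. If $r\ge1$, then $B(0)=0$.*

*Proof.* Differentiating (3.1), we obtain

$$
\Delta'\lambda'=-\sin k,\qquad \Delta'\lambda''=-\cos k-\Delta''(\lambda')^2 .
$$

The first identity gives the lower bound for $D$. If $|\lambda'|$ is small, then so is $|\sin k|$, and the second identity gives $D|\lambda''|\ge1/2$. Since $D\le C$, this proves (a).

Let $L(k)=-\rho^{-1}(\partial+ik)a(\partial+ik)$ act on periodic functions. If $E^*\ne\lambda(k)$ is another eigenvalue, then $\Delta(E^*)=\Delta(\lambda(k))$. By Rolle's theorem, $\Delta'$ vanishes between the two eigenvalues, so $|E^*-\lambda(k)|\ge cD(k)$. On the circle $|z-\lambda(k)|=cD(k)/2$ we therefore have

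$$
\|(1+L(k))(L(k)-z)^{-1}\|\le C\langle k\rangle^2/D(k).
$$

Moreover, $\|(L(k+h)-L(k))(1+L(k))^{-1}\|\le C|h|$ for complex $|h|\le1$. A Neumann series shows that the rank one Riesz projection and its eigenvalue are holomorphic in the stated disc, and that the projection is bounded. Its kernel is a product of eigenfunctions of $L(k+h)$ and of the adjoint. The differential equation bounds their derivatives by $C\langle k\rangle^C$. This proves (b).

For $0<|k|\le1$ we have $D=|\sin k|/|\lambda'|\ge c$. Thus (c) follows from (b), since $\lambda\asymp k^2$ and $\psi(\cdot,0)$ is constant. ∎

### 3.2 Convexity of the quasimomentum

Let $q(E)$ be the inverse of $\lambda|_{k>0}$, defined in the interior of the bands.

**Lemma 3.2 (Convexity).** *For all $\mu\ge0$,*

$$
q'''(E)\ge c\langle E\rangle^{-4},\qquad (E+\mu)q'''(E)+\tfrac32q''(E)\ge c(1+\mu)\langle E\rangle^{-4}. \tag{3.3}
$$

*Furthermore, $\lambda(k)=Ak^2-bk^4+O(k^6)$ near $k=0$, with $A,b>0$.*

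*Proof.* For $E\in\mathbb C$, let $e^{\pm\gamma(E)}$, $\gamma\ge0$, be the moduli of the Floquet multipliers. The function $\gamma$ is continuous, vanishes on the spectrum, and is positive and harmonic elsewhere. In the upper half-plane it is the imaginary part of a holomorphic function, whose boundary values on each band agree with $q$ up to a constant (compare [MO]). We differentiate the Herglotz representation of this function three times and obtain

$$
q'''(E)=\frac6\pi\int_{\mathbb R}\frac{\gamma(e)}{(e-E)^4}\,de .
$$

The function $\omega\mapsto\gamma(\omega^2)$ is also positive and harmonic in the upper half-plane, because $\omega^2\notin[0,\infty)$ there. The same argument gives, for $E=\omega^2$ and $\omega>0$,

$$
8\omega\big(Eq'''(E)+\tfrac32q''(E)\big)=\frac{d^3}{d\omega^3}q(\omega^2)=\frac6\pi\int_{\mathbb R}\frac{\gamma(\tau^2)}{(\tau-\omega)^4}\,d\tau .
$$

One open gap contributes at least $c\langle E\rangle^{-4}$ to the first integral and at least $c\langle\omega\rangle^{-4}$ to the second. This proves (3.3). As $\omega\to0$, the third derivative of $q(\omega^2)$ tends to $3bA^{-5/2}$, hence $b>0$. ∎

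We set

$$
h_\mu:=(\lambda+\mu)\lambda''-\tfrac12(\lambda')^2=2(\lambda+\mu)^{3/2}\big(\sqrt{\lambda+\mu}\,\big)''.
$$

**Lemma 3.3 (Sublevel sets in one dimension).** *Fix $e_0>0$. For all $N\ge1$, $\eta>0$ and $\mu\ge0$,*

$$
\big|\{|k|\le N:\ |\lambda''|\le\eta\}\big|\le CN^C\eta, \tag{3.4}
$$

$$
\big|\{|k|\le N:\ \lambda+\mu\ge e_0,\ |h_\mu|\le\eta(\lambda+\mu)\}\big|\le CN^C\eta . \tag{3.5}
$$

*Proof.* We may assume $\eta<c_0/2$ and $k>0$. By Lemma 3.1(a), we have $\lambda'\ge c_1:=\min\{c_0,\sqrt{c_0e_0}\}$ on both sets. In the variable $E=\lambda(k)$,

$$
-\frac{\lambda''}{(\lambda')^3}=q'',\qquad -\frac{h_\mu}{(\lambda')^3}=(E+\mu)q''+\tfrac12q'.
$$

The derivatives of the right hand sides are the quantities in (3.3). In each of the $O(N)$ bands, $E$ is therefore confined to an interval of length $CN^C\eta$. The claim follows from $dk\le dE/c_1$. ∎

### 3.3 Curvature lemma

For $k\in\mathbb R^2$ let $E(k)=\lambda_1(k_1)+\lambda_2(k_2)$ and

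$$
G:=\lambda_1''\lambda_2''(\lambda_1+\lambda_2)-\tfrac12(\lambda_1')^2\lambda_2''-\tfrac12(\lambda_2')^2\lambda_1''=4E^2\det\nabla^2\sqrt E .
$$

**Lemma 3.4 (Curvature).** *For all $N,\eta>0$,*

$$
\big|\{k:\ |k|\asymp N,\ |G(k)|\le\eta\}\big|\le C\langle N\rangle^CN^{-2}\,\eta\log(2+1/\eta). \tag{3.6}
$$

*Proof.* We write $h_{j,\mu}$ for the function $h_\mu$ of $L_j$.

*Step 1: Low frequencies.* Lemma 3.2 gives $h_{j,0}=-6A_jb_jk_j^4+O(k_j^6)$. Hence

$$
G=\lambda_2''h_{1,0}+\lambda_1''h_{2,0}\le-c|k|^4
$$

near $k=0$. For small $N$, the set in (3.6) is therefore empty unless $\eta\ge cN^4$. In that case its measure is at most $CN^2\le CN^{-2}\eta$.

From now on, $N\ge c$ and $E(k)\ge e_1$ for a fixed $e_1>0$. We choose a small $e_0\le e_1/4$ and set $w_j:=h_{j,0}/\lambda_j''$, which is defined almost everywhere by (3.4). Then $G=\lambda_1''\lambda_2''(w_1+w_2)$. By symmetry it suffices to consider $w_1\le w_2$. We put $\mu:=\max\{w_2,0\}$, a function of $k_2$.

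*Step 2: The region $\lambda_1+\mu\ge e_0$.* We claim that

$$
|G|\ge|\lambda_2''|\,|h_{1,\mu}| .
$$

For $w_2\ge0$ this is an identity. For $w_2<0$ it follows from $|w_1+w_2|\ge|w_1|$. For fixed $k_2$, estimate (3.5) bounds the measure of the relevant $k_1$ by $CN^C\min\{1,\eta/|\lambda_2''|\}$. Integration in $k_2$ with (3.4) gives (3.6) for this region.

*Step 3: The region $\lambda_1+\mu<e_0$.* Here $k_1$ is small, so $\lambda_1''\asymp1$ and $w_1=-3b_1k_1^4+O(k_1^6)$. The variable $k_2$ lies in the set

$$
\mathcal R=\{|k_2|\le CN:\ \lambda_2\ge2e_0,\ -C\le w_2\le e_0\}.
$$

On $\mathcal R$ we have $\lambda_2/2\le(\lambda_2')^2/(2\lambda_2'')\le\lambda_2+C$. Together with $(\lambda_2')^2\le C\lambda_2$ and Lemma 3.1(a), this gives $cN^{-2}\le\lambda_2''\le C$. Thus $|G|\le\eta$ implies $|w_1+w_2|\le CN^2\eta$.

By the expansion of $w_1$, for fixed $k_2$ this restricts $k_1$ to a set of measure at most $CN^2\eta|w_2|^{-3/4}$. On the other hand, (3.5) with $\mu=0$ gives

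$$
|\{k_2\in\mathcal R:|w_2|\le\tau\}|\le CN^C\tau .
$$

Hence $\int_{\mathcal R}|w_2|^{-3/4}dk_2\le CN^C$, which completes the proof. ∎

## 4 The dispersive estimate

By complex conjugation it suffices to consider $e^{-it\Lambda}$ with $t\ge0$. For $\chi\in C_c^\infty((0,\infty))$ and $N\in2^{\mathbb Z}$ we set

$$
S_N(t):=\mathcal D\,\chi(H/N^2)\,e^{-it\Lambda}.
$$

At the expense of changing $\chi$, the factor $\Lambda^\iota$ in $\mathcal D$ can be replaced by $N^\iota$. By (3.2), the kernel of $S_N(t)$ at $(x+n,x')$, $n\in\mathbb Z^2$, is then $(2\pi)^{-2}\check\Theta(n)$. Here $\check\Theta(z)=\int e^{iz\cdot k}\Theta(k)\,dk$ and

$$
\Theta(k)=N^\iota B_1(k_1)B_2(k_2)\,\theta(E(k)),\qquad \theta(E)=\chi(E/N^2)e^{-it\sqrt E}.
$$

The symbol $\Theta$ is supported in $|k|\asymp N$ and satisfies $|\Theta|\le C\langle N\rangle^C$. For $\iota=-1$ and small $N$ this uses Lemma 3.1(c).

**Proposition 4.1.** *For every $\sigma>0$ there is an exponent $m_0$, independent of $\chi$, such that*

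$$
\|S_N(t)\|_{L^1\to L^4}\le C\langle N\rangle^{m_0}\min\{N^{3/2},\langle t\rangle^{-1/2+\sigma}\}.
$$

*Proof of Theorem 2.3.* Elliptic regularity gives $\|S_N(t)\|_{L^2\to L^2}\le C\langle N\rangle^C$. Interpolation with Proposition 4.1, with weight $4/5$ on the latter, gives the bound from $L^{10/9}$ to $L^{10/3}$.

We sum over a dyadic partition of unity. The terms $N\le1$ cost a logarithm, which is absorbed by changing $\sigma$. For $N>1$ we write

$$
\chi(H/N^2)=N^{-2l}\tilde\chi(H/N^2)H^l,\qquad \tilde\chi(e)=e^{-l}\chi(e), \tag{4.1}
$$

with $l$ large. The sum then converges, and the theorem follows with $m=2l$. ∎

We use van der Corput's lemma with amplitudes of bounded variation [S, Chapter VIII]. We also use the following form of the stationary phase expansion [H, Section 7.7]. Let $\Phi$ have bounded derivatives of order $\ge2$ and $|\Phi''|\ge c$ on an interval containing the support of $\beta\in C_c^\infty$. Then, for $\tau\ge1$, $v\in\mathbb R$ and every $l$,

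$$
\int e^{i\tau(vy-\Phi(y))}\beta(y)\,dy=\tau^{-1/2}e^{i\tau(v\xi-\Phi(\xi))}\sum_{i<l}\tau^{-i}\beta_i(\xi)+O\big(\tau^{-l}\langle v-v_0\rangle^{-2}\big). \tag{4.2}
$$

Here $\Phi'(\xi)=v$, and $v_0$ is a fixed value of $\Phi'$. The $\beta_i$ are smooth and supported in $\operatorname{supp}\beta$. The main term is zero if no such $\xi$ exists.

*Proof of Proposition 4.1.* Since $\Theta$ is supported in $|k|\le C\langle N\rangle$, the Plancherel–Pólya inequality gives $\|\check\Theta\|_{\ell^4(\mathbb Z^2)}\le C\langle N\rangle^C\|\check\Theta\|_4$. It therefore suffices to estimate $\|\check\Theta\|_4$.

The Hausdorff–Young inequality gives $\|\check\Theta\|_4\le C\langle N\rangle^CN^{3/2}$. This proves the claim if $t$ is bounded, if $N\le t^{-1/3}$, or if $N\ge t^\sigma$. We may thus assume that $t$ is large, $\sigma$ is small, and

$$
t^{-1/3}\le N\le t^\sigma,\qquad T:=t/N .
$$

We write $X\lessapprox Y$ for $X\le C_\sigma t^{C\sigma}Y$ with an absolute constant $C$ in the exponent. Other constants may depend on $\sigma$. Our aim is to show $\|\check\Theta\|_4\lessapprox t^{-1/2}$.

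*Step 1: Partition of each frequency axis.* We partition $\{|k|\le C\langle N\rangle\}$ into $\lessapprox1$ intervals $I$ of two types.

- A *short* interval has length $\lessapprox t^{-1/3}$ and avoids a fixed neighborhood $[-k_0,k_0]$ of zero.
- For a *regular* interval there are a real polynomial $p$ of degree at most $d=d(\sigma)$ and a number $\alpha$ with $t^{-1/3}\lessapprox\alpha\le t$. On the concentric interval $4I$ they satisfy
$$
\|\lambda-p\|_{C^2}\le t^{-20},\qquad |p''|\asymp\alpha,\qquad |p^{(i)}|\le C\alpha|I|^{2-i}\ \ (i\ge2),\qquad T\alpha|I|^2\ge t^\sigma . \tag{4.3}
$$
Moreover, the variation of $B$ on $I$ is $\lessapprox1$.

We divide $[-k_0,k_0]$ into intervals of length $\asymp t^{-\sigma}$. By Lemma 3.1(c) they are regular, with $\alpha=1$ and a Taylor polynomial $p$. The $t^{-1/3}$-neighborhoods of the points of $\pi\mathbb Z\setminus\{0\}$ are declared short.

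At each remaining point $k$, Lemma 3.1 provides a disc of holomorphy of radius $\varrho(k)=c\langle N\rangle^{-3}\operatorname{dist}(k,\pi\mathbb Z)$. We divide the remaining set into $\lessapprox1$ intervals $J$ of length $\asymp t^{-\sigma}\varrho$. For $d$ large, the Taylor polynomial $p$ satisfies the first bound in (4.3) on $4J$. Cauchy's estimates give $|p''|\le t$ and the bound for the variation of $B$. By (3.4), $p''$ does not vanish identically.

Let $Z$ be the set of real parts of the complex zeros of $p''$, and let $\ell_0=t^{-1/3+C_1\sigma}$. The parts of $J$ within distance $\ell_0$ of $Z$ are declared short. We divide the rest of $J$ into $O(\log t)$ intervals $I$ with $|I|\le\operatorname{dist}(I,Z)/10$, and declare those with $|I|\le\ell_0$ short.

On the other intervals, the factorization of $p''$ gives the second and third bounds in (4.3). Estimate (3.4) implies $|I|\lessapprox\alpha$. Hence $t\ell_0^3\lessapprox T\alpha|I|^2$, and the last bound in (4.3) holds if the absolute constant $C_1$ is large.

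It remains to estimate the contribution of one rectangle $I_1\times I_2$. On a regular interval we can replace $\lambda_j$ by $p_j$ in $\theta(E(k))$. By the Hausdorff–Young inequality, the error in $L^4$ is $O(t^{-10})$.

*Step 2: At least one interval is short.* If both are short, the Hausdorff–Young inequality gives the bound $\lessapprox(t^{-2/3})^{3/4}=t^{-1/2}$.

Let $I_1$ be short and $I_2$ regular. The Hausdorff–Young inequality in $k_1$ and Minkowski's inequality produce the factor $|I_1|^{3/4}\lessapprox t^{-1/4}$. It therefore suffices to show, uniformly for $\mu=\lambda_1(k_1)\in[c,C\langle N\rangle^2]$, that

$$
\Big\|\int_{I_2}e^{iz_2k_2}B_2(k_2)\,\theta(p_2(k_2)+\mu)\,dk_2\Big\|_{L^4(dz_2)}\lessapprox t^{-1/4}. \tag{4.4}
$$

Let $\Omega=\sqrt{p_2+\mu}$. For dyadic $\eta\ge t^{-1/3}$, the set $\{\eta<|\Omega''|\le2\eta\}$ consists of boundedly many intervals. By (3.5), its measure is $\lessapprox\eta$. Van der Corput's lemma bounds its contribution in $L^\infty$ by $\lessapprox(t\eta)^{-1/2}$, and Plancherel's theorem bounds it in $L^2$ by $\lessapprox\eta^{1/2}$. The $L^4$ norm is thus $\lessapprox t^{-1/4}$.

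There are $O(\log t)$ such sets. The remaining set has measure $\lessapprox t^{-1/3}$ and is treated with the Hausdorff–Young inequality. This proves (4.4).

*Step 3: Two regular intervals, reduction to a single integral.* By the boundedness of the Hilbert transform, a function of one variable with bounded variation is an $L^4$ Fourier multiplier. We use this to remove the factor $N^\iota B_1B_2$, restricted to $I_1\times I_2$ and to $|k_j|\le CN$. For $\iota=-1$ and small $N$, Lemma 3.1(c) shows that one $B_j$ has supremum and variation $O(N)$ there.

It therefore suffices to estimate

$$
\mathcal K(z)=\int e^{iz\cdot k}\beta_1(k_1)\beta_2(k_2)\,\theta(P(k))\,dk,\qquad P=p_1+p_2,
$$

where $\beta_j$ is a bump function adapted to $2I_j$ that equals one on $I_j$. Writing $\theta(E)=\int\hat\theta(s)e^{-isE}ds$, we separate the variables:

$$
\mathcal K(z)=\int\hat\theta(s)K_1(s,z_1)K_2(s,z_2)\,ds,\qquad K_j(s,z_j)=\int e^{i(z_jk-sp_j(k))}\beta_j(k)\,dk .
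$$

We apply (4.2) to $\hat\theta$, with the large parameter $tN\ge t^{2/3}$. The main term is $N^{3/2}t^{-1/2}e^{-it^2/(4s)}$ times a smooth amplitude supported in $s\asymp T$. For such $s$ we apply (4.2) to $K_j$, rescaled to unit length, with the large parameter $s\alpha_j|I_j|^2\ge ct^\sigma$.

For large $l$, the remainders are $O(t^{-20})$, in $L^1(ds)$ for $\hat\theta$ and in $L^4(dz_j)$ for $K_j$. Since $\|\hat\theta\|_1\le Ct$ and $\|K_j\|_4\le C$, we obtain, up to an error $O(t^{-10})$ in $L^4$,

$$
\mathcal K(z)=\mathcal A\,\mathcal J(z),\qquad \mathcal A=\frac{N^{5/2}}{t^{3/2}\sqrt{\alpha_1\alpha_2}},\qquad \mathcal J(z)=\int_{W_z}e^{i\Gamma(s,z)}b(s,z)\,ds .
$$

Here $W_z$ is the interval of those $s\asymp T$ for which $z_j=sp_j'(\xi_j)$ has a solution $\xi_j\in2I_j$ for $j=1,2$, and

$$
\Gamma=-\frac{t^2}{4s}+\sum_{j=1}^2\big(z_j\xi_j-sp_j(\xi_j)\big).
$$

Each $\xi_j$ is monotone in $s$. The supremum and the variation of $b(\cdot,z)$ are therefore uniformly bounded.

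Differentiation in $s$ gives

$$
\Gamma'=\frac{t^2}{4s^2}-P(\xi),\qquad \Gamma''=-\frac{t^2}{2s^3}+\frac1s\sum_j\frac{p_j'(\xi_j)^2}{p_j''(\xi_j)}.
$$

Let $G_p$ be defined like $G$, with $p_j$ in place of $\lambda_j$. We arrive at the identity

$$
\Gamma'+\frac s2\,\Gamma''=-\frac{G_p(\xi)}{p_1''(\xi_1)\,p_2''(\xi_2)}. \tag{4.5}
$$

*Step 4: Level sets of $\mathcal J$.* For $\ell>0$ let

$$
X_\ell(z)=\{s\in W_z:\ |\Gamma'|\le\ell^{-1},\ |\Gamma''|\le\ell^{-2}\}.
$$

The functions $\Gamma'$ and $\Gamma''$ are semialgebraic in $s$, with complexity bounded in terms of $d$. Hence [BCR], $W_z\setminus X_\ell(z)$ consists of boundedly many intervals, on each of which either $|\Gamma''|\ge\ell^{-2}$, or $\Gamma'$ is monotone and $|\Gamma'|\ge\ell^{-1}$. Van der Corput's lemma gives

$$
|\mathcal J(z)|\le C_2\ell+C_2|X_\ell(z)| .
$$

By Chebyshev's inequality,

$$
\big|\{|\mathcal J|>2C_2\ell\}\big|\le\ell^{-1}\int|X_\ell(z)|\,dz . \tag{4.6}
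$$

Let $C_3N^{-2}\le\ell\le CT$ with $C_3$ large. In the double integral over $(s,z)$ in (4.6) we substitute $z_j=sp_j'(\xi_j)$. The Jacobian is at most $CT^2\alpha_1\alpha_2$.

For fixed $\xi$, the condition $|\Gamma'|\le\ell^{-1}$ confines $s$ to a set of measure at most $CT/(N^2\ell)$. It also forces $P(\xi)\asymp N^2$, hence $|\xi|\asymp N$. By (4.5), the point $\xi$ must satisfy

$$
|G_p(\xi)|\le\eta:=C\alpha_1\alpha_2T\ell^{-2}.
$$

We have $\eta\ge t^{-3}$ and $|G-G_p|\le t^{-10}$. By Lemma 3.4, these $\xi$ form a set of measure $\lessapprox N^{-2}\eta$. Altogether,

$$
(\mathcal A\ell)^4\,\big|\{|\mathcal J|>2C_2\ell\}\big|\lessapprox\mathcal A^4\ell^3\cdot T^2\alpha_1\alpha_2\cdot\frac T{N^2\ell}\cdot\frac{\alpha_1\alpha_2T}{N^2\ell^2}=\frac{N^2}{t^2}.
$$

Since $|\mathcal J|\le CT$, only $O(\log t)$ dyadic values of $\ell$ occur.

It remains to consider the set where $|\mathcal J|\le CN^{-2}$. There $\mathcal A|\mathcal J|\lessapprox N^{1/2}t^{-7/6}$, and the support of $\mathcal J$ has measure $\lessapprox T^2$. This set contributes $\lessapprox t^{-8/3}$ to $\|\mathcal A\mathcal J\|_4^4$. We conclude that $\|\mathcal K\|_4\lessapprox t^{-1/2}$. Renaming $\sigma$ completes the proof. ∎

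## 5 The uniform estimate

The energy estimate does not tolerate the loss $t^\sigma$ of Proposition 4.1. We avoid it by applying Plancherel's theorem in the variable $s$.

### 5.1 Two auxiliary lemmas

The first lemma concerns a single operator $L=L_j$.

**Lemma 5.1 (Smoothing).** *Let $N\ge1$ and $r\le2$, and let $U\subset[0,N^2]$ be a union of $O(N)$ intervals. Set $Q(s)=\partial_x^r1_U(L)e^{-isL}$.*

*(a) For every $T>0$ and every interval $W\subset[T,\infty)$, the kernel of $Q(s)$ satisfies*

$$
\sup_{x,x'}\int_W|Q(s;x,x')|^2\,ds\le CN^C\big(|W|/T+|U|\big).
$$

*(b) If $U$ has distance at least $\nu$ from the band edges, then*

$$
\sup_x\int_{\mathbb R}|Q(s)\phi(x)|^2\,ds\le CN^C\nu^{-1}\|\phi\|_{10/9}^2 .
$$

*Proof.* (a) We split the integral (3.2) according to the size of $|\lambda'|$. Since $q'$ is convex on each band, the part with $|\lambda'|\le c_0$ consists of $O(N)$ intervals $J$. On each of them, $|\lambda''|\ge c_0$, and Lemma 3.1 gives

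$$
\int_J|B'|\le CN^C\int_JD^{-1}\le CN^C\int_J|\lambda''|\le CN^C .
$$

By van der Corput's lemma, this part of the kernel is at most $CN^Cs^{-1/2}$.

In the part with $|\lambda'|>c_0$, we substitute $E=\lambda(k)$, separately for $k>0$ and $k<0$. Plancherel's theorem bounds its squared $L^2(ds)$ norm by $CN^C|U|$.

(b) The function $q'$ is positive and convex on each band, with integral $\pi$. Hence $1/|\lambda'|=q'\le\pi/\nu$ on $U$. Let $\tilde\phi(k)=\int\phi\,\overline{\psi(\cdot,k)}\,\rho$. The same substitution and Plancherel's theorem give

$$
\int|Q(s)\phi(x)|^2ds\le CN^C\nu^{-1}\int_{\{\lambda\le N^2\}}|\tilde\phi|^2\,dk .
$$

The last integral is bounded by $C\|\phi\|_2^2$ and by $CN^C\|\phi\|_1^2$. Interpolation gives the claim. ∎

**Lemma 5.2 (Spectral windows).** *Let $t,N>0$, $T=t/N$ and $0<\nu\le N^2$. Let $\zeta$ be smooth and supported in an interval of length $O(\nu)$ on which $E\asymp N^2$, with $|\zeta^{(i)}|\le C_i\nu^{-i}$. Then there are an interval $W\subset[cT,CT]$ with $|W|\le CT\nu N^{-2}$ and a function $\hat\theta$ with $|\hat\theta|\le CN^{3/2}t^{-1/2}$ such that, for every $l$,*

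$$
\sup_E\Big|\zeta(E)e^{-it\sqrt E}-\int_W\hat\theta(s)e^{-isE}ds\Big|\le C_l\,(t\nu^2N^{-3})^{-l}.
$$

*Proof.* Let $\hat\theta(s)=\frac1{2\pi}\int e^{i(sE-t\sqrt E)}\zeta(E)\,dE$. The second derivative of the phase is $\asymp tN^{-3}$, so van der Corput's lemma gives the pointwise bound.

On the supporting interval, $t/(2\sqrt E)$ ranges over an interval $W_0$ of length at most $CT\nu N^{-2}$. Let $W$ be the $cT\nu N^{-2}$-neighborhood of $W_0$. For $s\notin W$, integration by parts gives

$$
|\hat\theta(s)|\le C_l\,\nu\,\big(\nu\operatorname{dist}(s,W_0)\big)^{-l-1}.
$$

We integrate this over the complement of $W$. ∎

### 5.2 Proof of Theorem 2.4

The bound for the symbol $\Theta$ gives $\|S_N(t)\|_{L^1\to L^\infty}\le CN^2\langle N\rangle^C$. Together with (4.1), this settles $t\le1$. It also shows that the frequencies $N\le t^{-1/3}$ contribute at most $Ct^{-2/3}\|\phi\|_1$.

Let now $t\ge1$ and $N\ge t^{-1/3}$, and fix $\nu\in[t^{-1/4},1]$. We will use Lemma 5.2 with the widths $N^2$ and $\nu$. In both cases its error is $O(\langle N\rangle^Ct^{-3})$ for a suitable $l$. By (3.2), such errors contribute $O(\langle N\rangle^Ct^{-2}\|\phi\|_1)$ to $\|S_N(t)\phi\|_\infty$, and we omit them.

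Let $V=[0,C\langle N\rangle^2]$, so large that $S_N(t)=S_N(t)1_V(L_1)1_V(L_2)$. For sets $V_1,V_2\subset V$, let $Q_j(s)=\partial_j^{r_j}1_{V_j}(L_j)e^{-isL_j}$. Lemma 5.2 gives

$$
\big|S_N(t)1_{V_1}(L_1)1_{V_2}(L_2)\phi(x)\big|\le C\langle N\rangle^2N^{1/2}t^{-1/2}\int_W|Q_1(s)Q_2(s)\phi(x)|\,ds , \tag{5.1}
$$

where we used $N^{\iota+3/2}\le\langle N\rangle^2N^{1/2}$.

*Step 1: Small $N$.* Take $V_1=V_2=V$. The Cauchy–Schwarz inequality in $s$ and Lemma 5.1(a) give

$$
\|S_N(t)\phi\|_\infty\le C\langle N\rangle^CN^{1/2}t^{-1/2}\|\phi\|_1 .
$$

The frequencies $N\le\nu^{1/2}$ therefore contribute at most $C\nu^{1/4}t^{-1/2}\|\phi\|_1$.

In the remaining steps $N^2>\nu$. Let $U_j$ be the part of $V$ within distance $\nu$ of the band edges of $L_j$, and let $U_j'=V\setminus U_j$. We split $V\times V$ into $U_1\times U_2'$, $U_1'\times V$ and $U_1\times U_2$.

*Step 2: One energy is far from the edges.* For $U_1\times U_2'$ we apply Lemma 5.1(a) to the kernel of $Q_1$, and Lemma 5.1(b) to $Q_2\phi(x_1',\cdot)$. By the Cauchy–Schwarz inequality, the integral in (5.1) is at most

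$$
C\langle N\rangle^C\nu^{-1/2}\int\|\phi(x_1',\cdot)\|_{10/9}\,dx_1'\le C\langle N\rangle^C\nu^{-1/2}R^{1/10}\|\phi\|_{10/9}.
$$

The set $U_1'\times V$ is treated in the same way, with the variables exchanged.

*Step 3: Both energies are close to edges.* We split $U_1\times U_2$ into $O(\langle N\rangle^2)$ rectangles $V_1\times V_2$, where $V_j$ lies within distance $\nu$ of a single edge $e_j$. On such a rectangle we may multiply $\chi(E/N^2)$ by a cutoff of width $O(\nu)$ centered at $e_1+e_2$ without changing the operator.

Lemma 5.2 then gives (5.1) with $|W|\le CT\nu N^{-2}$. By Lemma 5.1(a), the integral in (5.1) is at most $C\langle N\rangle^C\nu N^{-2}\|\phi\|_1$. The contribution of $U_1\times U_2$ is thus at most

$$
C\langle N\rangle^C\nu N^{-3/2}t^{-1/2}\|\phi\|_1 .
$$

*Step 4: Conclusion.* We sum over dyadic $N$. For $N\le1$ we use $\sum_{N>\sqrt\nu}\nu N^{-3/2}\le C\nu^{1/4}$. For $N>1$ we use (4.1), noting that $H^l\phi$ is again supported in $B_R$. With $\|\phi\|_1\le CR^{1/5}\|\phi\|_{10/9}$, we arrive at

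$$
\|\mathcal De^{-it\Lambda}\phi\|_\infty\le Ct^{-1/2}\big(\nu^{1/4}R^{1/5}+\nu^{-1/2}R^{1/10}\big)\|\phi\|_{W^{m,10/9}}.
$$

The choice $\nu=\max\{R^{-2/15},t^{-1/4}\}$ gives (2.4). This proves Theorem 2.4 and completes the proof of Theorem 2.2. ∎

## References

[A1] S. Alinhac. The null condition for quasilinear wave equations in two space dimensions I. *Invent. Math.* 145, 2001.

[A2] S. Alinhac. The null condition for quasilinear wave equations in two space dimensions II. *Amer. J. Math.* 123, 2001.

[ALR] G. Allaire, A. Lamacz-Keymling, and J. Rauch. Crime pays; homogenized wave equations for long times. *Asymptot. Anal.* 128, 2022.

[ACK] G. I. Arkhipov, V. N. Chubarikov, and A. A. Karatsuba. *Trigonometric Sums in Number Theory and Analysis.* De Gruyter, 2004.

[BG] A. Benoit and A. Gloria. Long-time homogenization and asymptotic ballistic transport of classical waves. *Ann. Sci. Éc. Norm. Supér.* 52, 2019.

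[BCR] J. Bochnak, M. Coste, and M.-F. Roy. *Real Algebraic Geometry.* Springer, 1998.

[B] G. Borg. Eine Umkehrung der Sturm-Liouvilleschen Eigenwertaufgabe. *Acta Math.* 78, 1946.

[BoG] V. Borovyk and M. Goldberg. The Klein–Gordon equation on $\mathbb Z^2$ and the quantum harmonic lattice. arXiv:1304.6353.

[C1] S. Cuccagna. Dispersion for Schrödinger equation with periodic potential in 1D. *Comm. Partial Differential Equations* 33, 2008.

[C2] S. Cuccagna. On dispersion for Klein Gordon equation with periodic potential in 1D. arXiv:0711.4190.

[CV] S. Cuccagna and N. Visciglia. Scattering for small energy solutions of NLS with periodic potential in 1D. arXiv:0808.3454.

[DLS] T. Dohnal, A. Lamacz, and B. Schweizer. Dispersive homogenized models and coefficient formulas for waves in general periodic media. arXiv:1401.7839.

[DR] T. Dohnal and D. Rudolf. NLS approximation for wavepackets in periodic cubically nonlinear wave problems in $\mathbb R^d$. arXiv:1710.07077.

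[DG] M. Duerinckx and A. Gloria. Large-scale dispersive estimates for acoustic operators: homogenization meets localization. arXiv:2304.14046.

[E] M. S. P. Eastham. *The Spectral Theory of Periodic Differential Equations.* Scottish Academic Press, 1973.

[ES] L. Erdős and M. Salmhofer. Decay of the Fourier transform of surfaces with vanishing curvature. *Math. Z.* 257, 2007.

[F] N. E. Firsova. On the time decay of a wave packet in a one-dimensional finite band periodic lattice. *J. Math. Phys.* 37, 1996.

[G] P. Godin. Lifespan of solutions of semilinear wave equations in two space dimensions. *Comm. Partial Differential Equations* 18, 1993.

[H] L. Hörmander. *The Analysis of Linear Partial Differential Operators I.* Springer, 1983.

[Ho] A. Hoshiga. The initial value problems for quasi-linear wave equations in two space dimensions with small data. *Adv. Math. Sci. Appl.* 5, 1995.

[J] F. John. Blow-up for quasi-linear wave equations in three space dimensions. *Comm. Pure Appl. Math.* 34, 1981.

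[KPV] C. E. Kenig, G. Ponce, and L. Vega. Oscillatory integrals and regularity of dispersive equations. *Indiana Univ. Math. J.* 40, 1991.

[KL] D. I. Ketcheson and R. J. LeVeque. Shock dynamics in layered periodic media. arXiv:1105.2892.

[KP] S. Klainerman and G. Ponce. Global, small amplitude solutions to nonlinear evolution equations. *Comm. Pure Appl. Math.* 36, 1983.

[K] E. Korotyaev. The propagation of the waves in periodic media at large time. *Asymptot. Anal.* 15, 1997.

[LY] R. J. LeVeque and D. H. Yong. Solitary waves in layered nonlinear media. *SIAM J. Appl. Math.* 63, 2003.

[MO] V. A. Marchenko and I. V. Ostrovskii. A characterization of the spectrum of Hill's operator. *Math. USSR Sb.* 26, 1975.

[QK] M. Quezada de Luna and D. I. Ketcheson. Numerical simulation of cylindrical solitary waves in periodic media. arXiv:1209.5164.

[SS] F. Santosa and W. W. Symes. A dispersive effective medium for wave propagation in periodic composites. *SIAM J. Appl. Math.* 51, 1991.

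[S] E. M. Stein. *Harmonic Analysis.* Princeton University Press, 1993.

[T] M. E. Taylor. *Partial Differential Equations III: Nonlinear Equations.* Springer, second edition, 2011.

[Y] D. Yu. Global existence for a scalar quasilinear wave equation in two space dimensions beyond the cubic null condition. arXiv:2609.14908.
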